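\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\dico{\mathbf{\Phi}}
\newcommand\sensing{\mathbf{\Psi}}
\newcommand\ip[2]{\langle #1, #2\rangle}
\newcommand\eps{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{Compressed Sensing and Arbitrary Dictionaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that efficient compressed sensing of typical sparse signals, from an almost optimal number of measurements, requires no assumption on the dictionary. Let a signal consist of $S$ terms drawn independently from a known distribution of atoms and coefficients, in an arbitrary dictionary of $K$ atoms. For every $\eps>0$ it can be reconstructed in polynomial time, to any inverse polynomial accuracy and stably under noise, from $S^{1+\eps}\,\mathrm{polylog}(K)$ random measurements. In the same model, sparse regression with an arbitrary design matrix can be solved in polynomial time at the minimax prediction rate, up to a factor $S^{\eps}$ and logarithms. The decoder builds a preconditioner from the data while it maintains weights that provably dominate the posterior distribution of the support.
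\end{abstract}

\section{Introduction}

Compressed sensing \cite{crt,donoho} reconstructs a signal from few linear measurements by exploiting its sparsity. Many signals are sparse only in a redundant dictionary $\dico=(\varphi_1,\dots,\varphi_K)\in\R^{d\times K}$. The task is then to recover $y=\dico x$, where $x$ has at most $S$ non-zero entries, from $s=Ay$ with a random matrix $A\in\R^{n\times d}$.

Rauhut, Schnass and Vandergheynst \cite{rsv} proved that $A\dico$ inherits small restricted isometry constants from $\dico$ once $n\geq CS\log(K/S)$. Thus Basis Pursuit succeeds for incoherent dictionaries. They closed by asking whether incoherence can be relaxed. The question matters because oversampled Gabor systems, finely gridded damped sinusoids and many other useful dictionaries contain almost parallel atoms.

The obstacle is purely computational. For every $\dico$, a number $n\geq CS\log K$ of Gaussian measurements preserves the distances between all $S$-sparse signals \cite{cenr}, so exhaustive search recovers $y$ in time $K^{O(S)}$. Efficient decoders are known when the analysis coefficients of $y$ in a tight frame are compressible \cite{cenr}, when near-optimal sparse approximations can be computed \cite{dnw}, and for special dependency structures among the atoms \cite{kkmr}. In the worst case, however, finding sparse approximations is hard \cite{natarajan,zwj}, even if considerably more than $S$ atoms may be used \cite{fkt}.

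It is therefore natural to consider random signals. The classical results of this kind \cite{candesplan,tropp08} still need small coherence. Indeed, a random sub-dictionary of a coherent dictionary is often ill-conditioned, see \cite{schnass}. The closest earlier work is due to Chandrasekaran, Meka and Stavropoulos \cite[Theorem 1.2]{cms}, who treated arbitrary matrices in the setting of regression.

\begin{Theorem}[\cite{cms}]\label{thm:cms}
Let the columns of $\sensing\in\R^{n\times K}$ have norm at most $\sqrt n$. Let $x$ be any vector on a uniformly random support of size $S$ with $\|\sensing x\|_2\leq\sqrt n$. Put $\mathrm{cond}=\max\{\|z\|_2:\|z\|_0\leq S,\ \|\sensing z\|_2=\sqrt n\}$. From $\sensing x$ corrupted by $\sigma$-subgaussian noise one can compute, in time polynomial in $n,K,\log\mathrm{cond}$ and $1/\eta$, a vector $\hat x$ with
\[
\frac1n\|\sensing(\hat x-x)\|_2^2\leq \frac{C\sigma S\log\log\mathrm{cond}}{\sqrt n}\Big(\frac{S}{\sqrt\eta}+\sqrt{\log K}\Big).
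\]
This holds with probability $1-\eta$ over the support and $0.9$ over the remaining randomness.
\end{Theorem}

To reach a squared error $\Delta$, this bound needs about $S^4/\Delta^2$ observations. The same authors show that their preconditioners, which are computed from the matrix alone, must in general set aside of the order of $S^2$ columns.

Here we obtain an almost linear dependence on $S$. Throughout, $\|\varphi_i\|_2\leq1$ and
\begin{equation}\label{model}
y=\dico x=\sum_{a=1}^S x_a\varphi_{i_a},\qquad (i_1,x_1),\dots,(i_S,x_S)\ \text{independent with law }\nu .
\end{equation}
The vector $x\in\R^K$ collects the coefficients, those of a repeated atom being added. The law $\nu$ on $\{1,\dots,K\}\times\R$ is arbitrary, apart from the normalisation $\E|x_a|\leq1$. For instance, the atoms may be uniform and the coefficients Gaussian, random signs, or all equal to one. The decoder knows $\dico$, $S$ and $\nu$, in the sense that it can evaluate $\nu(\{i\}\times I)$ for intervals $I$.

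Our main result, Theorem~\ref{thm:cs}, says that for every dictionary and every fixed $\eps>0$,
\[
n= S^{1+\eps}\,\mathrm{polylog}(KS/\Delta)
\]
measurements suffice to recover $y$ with squared error $\Delta$, in time polynomial in the dimensions, $S$ and $1/\Delta$. For regression, Corollary~\ref{cor:regression} gives the rate $\sigma^2S^{1+\eps}/n$ up to logarithms, for every design. The minimax rate is $\sigma^2S\log(K/S)/n$ \cite{rwy}. Note that Theorem~\ref{thm:cms} allows arbitrary coefficients, whereas we need their law.

The decoder adapts its geometry to the data, and the difficulty is to show that the support still looks random in this geometry. Several ingredients have familiar origins. Revealing a signal through many weak Gaussian observations is the principle of stochastic localisation \cite{eldan}. Preconditioning by a weighted covariance of the atoms occurs in sparse Bayesian learning \cite{wipfrao}. One of our weight updates resembles Mahler's filter for multi-target tracking \cite{mahler}, and the spanning tree estimates are of the kind used in cluster expansions.

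Section~\ref{sec:algo} describes the algorithm. Section~\ref{sec:analysis} shows that it finds a sparse approximation of a random sum of arbitrary vectors. Section~\ref{sec:cs} derives the results on regression and compressed sensing, and one technical lemma is proved in the appendix. Running times count operations on real numbers, including square roots, exponentials and draws of uniform, exponential and Gaussian variables.

\section{A Reweighting Algorithm}\label{sec:algo}

We first treat a finite version of the problem. Let $(v_\omega)_{\omega\in\Omega}$ be a list of vectors in $\R^n$. We observe
\begin{equation}\label{finite}
f+\sigma g,\qquad f=v_{\omega_1}+\dots+v_{\omega_S},
\end{equation}
where the $\omega_a$ are independent and uniform on $\Omega$ and $g$ is an independent standard Gaussian vector. We look for a few vectors of the list whose span almost contains $f$.

Fix an integer $t\geq1$ and an integer $\lambda\geq\lambda_0(t)$ with
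\begin{equation}\label{lambda}
e^\lambda\geq\max\big\{|\Omega|,\ n,\ S,\ \max_\omega\|v_\omega\|_2/\sigma\big\}.
\end{equation}
Constants in $O(\cdot)$ depend only on $t$, and $\lambda_0(t)$ is taken large compared with them. By scaling we assume $\sigma=1$. The parameters are
\begin{gather*}
\rho=\lambda^{-2},\qquad \alpha=\lambda^{-7},\qquad T=\lambda^9,\qquad \delta=\lambda^{-2t-12},\qquad \gamma=\delta^{t+2},\qquad L=\gamma^{-3},\\
N=S\lambda^2,\qquad \theta=\delta N^{-1/t},\qquad Z=6N/\theta .
\end{gather*}
We repeat every entry of the list $\lambda^2N^2$ times. This does not change the problem, and afterwards $\lambda^2N^2\leq|\Omega|\leq e^{4\lambda}$. For $B\subset\Omega$ we write $v_B=\sum_{\omega\in B}v_\omega$.

The decoder starts by hiding the unknown terms among decoys of its own. This gives it access to random samples of the enlarged support. Let $\Lambda\subset\Omega$ contain each element independently with probability $p=N/|\Omega|$. Given $\Lambda$, let $R_1,\dots,R_T$ be independent subsets that contain each element of $\Lambda$ independently with probability $\delta$. Let $g_1,\dots,g_T$ be standard Gaussian vectors, independent of each other and of these sets.

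\begin{lemma}\label{lem:decoy}
These objects can be coupled with \eqref{finite} so that, with probability at least $1-2\lambda^{-2}$, the decoder knows all the sets $R_j$, all the vectors $v_\Lambda+\sqrt T g_j$, and a set $\Lambda_0\subset\Lambda$ with $f=v_\Lambda-v_{\Lambda_0}$.
\end{lemma}

\begin{proof}
The decoder draws $(\tilde\Lambda,R_1,\dots,R_T)$ from the prescribed law. The number of elements of $\tilde\Lambda$ in none of the $R_j$ is binomial with mean $N(1-\delta)^T\geq N/2$. So it is at least $S$, except with probability $e^{-N/16}$. The decoder deletes $S$ of these elements uniformly at random and calls the remainder $\Lambda_0$.

Given $\Lambda_0$ and the $R_j$, the deleted set is a uniform $S$-subset of $\Omega\setminus\Lambda_0$. The same is true of $\{\omega_1,\dots,\omega_S\}$ conditionally on the $\omega_a$ being distinct and outside $\Lambda_0$, which fails with probability at most $SN/|\Omega|\leq\lambda^{-2}$. Put $\Lambda=\Lambda_0\cup\{\omega_1,\dots,\omega_S\}$ if neither failure occurs, and $\Lambda=\tilde\Lambda$ otherwise. This gives the right joint law.

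The noise is split in the standard way, cf.~\cite{rasines}. Draw independent standard Gaussian vectors $z_1,\dots,z_T$ with average $\bar z$. The vectors $g_j=g/\sqrt T+z_j-\bar z$ are independent standard Gaussians, and $f+g+v_{\Lambda_0}+\sqrt T(z_j-\bar z)=v_\Lambda+\sqrt Tg_j$.
\end{proof}

The algorithm runs for $T$ rounds. It keeps weights on candidates, which serve as inflated posterior probabilities, and a noise covariance $\Gamma_j$, which shrinks slowly except in directions that carry weight. In each round it looks at $v_\Lambda$ through noise of covariance $\Gamma_j$ and multiplies each weight by an approximate likelihood ratio.

The true likelihood ratio of a candidate depends on its inner product with the rest of the signal. We treat large and small contributions to this inner product differently. Strongly correlated candidates are merged into clusters of at most $t$ elements. The sum of the many weak correlations is estimated from the sample $R_j$, in a step that we call the survey.

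We need some notation. Given a hypergraph $H$ on $\Omega$, a set $B$ is \emph{connected} if the hyperedges contained in $B$ connect it. The \emph{components} of a set are its maximal connected subsets, and they partition it. The state after round $j$ consists of
\begin{itemize}
\item a positive definite matrix $\Gamma_j$, with inner product $\ip vw_j=v^\top\Gamma_j^{-1}w$ and norm $\|\cdot\|_j$,
\item a hypergraph $H_j$, with $\CC_j$ the family of its non-empty connected sets of size at most $t$,
\item a weight $u_j(B)>0$ for each $B\in\CC_j$.
\end{itemize}
Initially $\Gamma_0=(1-\alpha)^{-T}\,T\,I$, the hypergraph $H_0$ has no edges, and $u_0(\{\omega\})=Z/|\Omega|$. The \emph{pieces} of round $j$ are the members of
\[
\PP_j=\{P\in\CC_{j-1}:\ \|v_P\|_{j-1}\leq\rho\}.
\]
Let $[a]_\gamma$ be the point of $[-\gamma,\gamma]$ closest to $a$. For $P\in\PP_j$ and $B,E\subset\Omega$ put
\begin{equation}\label{def:h}
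h_P(B)=\sum_{C}\big[\ip{v_P}{v_C}_j\big]_\gamma,\qquad
b_P(E)=\delta^{-|E|}\sum_{B\subset E}(-1)^{|E\setminus B|}h_P(B),
\end{equation}
where $C$ runs through those components of $B$ in $H_{j-1}$ that are pieces. The survey will estimate $h_P(\Lambda)$. Round $j$ has four steps.

\begin{description}
\item[1. Geometry.] Set
\[
M_j=L\sum_{B\in\CC_{j-1}}u_{j-1}(B)\sum_{P\in\PP_j,\,P\subset B}v_Pv_P^\top,\qquad \Gamma_j=(1-\alpha)\Gamma_{j-1}+M_j .
\]

\item[2. Survey.] This step runs in continuous time $\tau\in[0,1]$. For $B\in\CC_{j-1}$ and $R\subset B$ start with $w_0(B,R)=u_{j-1}(B)\delta^{|R|}(1-\delta)^{|B\setminus R|}$. Each $E\in\CC_{j-1}$ is \emph{announced} at random times, at rate
\[
r_\tau(E)+\one[E\subset R_j],\qquad\text{where}\quad r_\tau(E)=\sum_{(B,R):\,E\subset R}w_\tau(B,R)>0 .
\]
When $E$ is announced, every $w(B,R)$ with $E\subset R$ is multiplied by $1+1/r_{\tau-}(E)$. Between announcements $w$ is constant. At the end put
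\[
u_j'(B)=\sum_{R\subset B}w_1(B,R),\qquad
\hat h_P=\sum_{E\text{ announced}}b_P(E)-\int_0^1\sum_{E\in\CC_{j-1}}r_\tau(E)b_P(E)\,d\tau ,
\]
counting announcements with multiplicity.

\item[3. Observation.] Add independent $\mathcal N(0,\Gamma_j-TI)$ noise to $v_\Lambda+\sqrt Tg_j$. This gives $o_j=v_\Lambda+\xi_j$, where $\xi_j$ has law $\mathcal N(0,\Gamma_j)$ given $\Lambda$, the samples and all earlier steps. With $\psi(a)=\min\{e,e^a\}$ put
\[
\kappa_j(P)=\psi\Big(\ip{v_P}{o_j}_j-\tfrac12\|v_P\|_j^2-\hat h_P\Big)\quad\text{for }P\in\PP_j,
\]
and $\kappa_j(B)=1$ for all other $B\in\CC_{j-1}$.

\item[4. Merging.] Disjoint pieces $P,P'$ \emph{collide} if $|\ip{v_P}{v_{P'}}_j|>\gamma$. Obtain $H_j$ from $H_{j-1}$ by adding the hyperedge $P\cup P'$ for every colliding pair. For $B\in\CC_j$ put
\[
u_j(B)=\prod_C u_j'(C)\kappa_j(C),
\]
where $C$ runs through the components of $B$ in $H_{j-1}$.
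\end{description}

Step 3 is possible because $\Gamma_j\succeq(1-\alpha)^j\Gamma_0\succeq TI$. Each announcement raises the sum of the $w(B,R)$ by exactly one. Hence the total rate grows at most linearly with the number of announcements, and this number is almost surely finite. Clearly $u_j'\geq u_{j-1}$.

The \emph{transcript} consists of the announced sets, their times, and the vectors $o_j$. All the quantities $\Gamma_j,H_j,u_j,w_\tau,\hat h_P$ are functions of the transcript. The transcript does not record whether an announced set lies in $R_j$.

We note three consequences of Step 1. Every piece satisfies $\|v_P\|_j^2\leq2\rho^2$. Since $M_j\preceq\Gamma_j$, we have
\begin{equation}\label{frame}
\sum_{B\in\CC_{j-1}}u_{j-1}(B)\sum_{P\in\PP_j,\,P\subset B}\ip v{v_P}_j^2\leq\|v\|_j^2/L\qquad\text{for all }v\in\R^n.
\end{equation}
In particular, for every $P\in\PP_j$,
\begin{equation}\label{def:q}
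q_P(B):=\min\Big\{1,\ \gamma^{-2}\!\!\sum_{P'\in\PP_j,\,P'\subset B}\!\!\ip{v_P}{v_{P'}}_j^2\Big\}
\quad\text{satisfies}\quad\sum_{B\in\CC_{j-1}}u_{j-1}(B)q_P(B)\leq\gamma .
\end{equation}

\section{Sparse Approximation by Reweighting}\label{sec:analysis}

We follow the algorithm along a decreasing sequence of good events. Let $G_0=\{|\Lambda|\leq2N\}$. Let $G_j$ be the event that $G_{j-1}$ holds and that
\begin{itemize}
\item[(a)] every component of $\Lambda$ in $H_{j-1}$ belongs to $\PP_j$;
\item[(b)] every component of $\Lambda$ in $H_j$ has at most $t$ elements;
\item[(c)] $|\hat h_P-h_P(\Lambda)|\leq\delta$ and $|\ip{v_P}{\xi_j}_j|\leq\frac12$ for all $P\in\PP_j$;
\item[(d)] $\sum_{B\in\CC_j}u_j(B)\leq(1+j/T)Z$;
\item[(e)] $\sum_{k=1}^j\big(\ip{v_B}{\xi_k}_k+\frac14\|v_B\|_k^2\big)\geq-2\lambda^2$ for all $B\subset\Omega$ with $|B|\leq t$.
\end{itemize}
Conditions (b), (d) and (e) are trivially true for $j=0$. The event $G_j$ is determined by $\Lambda$ and the transcript of the first $j$ rounds. We will often use that there are at most $e^{4t\lambda}$ non-empty sets of size at most $t$, and that $e^{4t\lambda}e^{-\lambda^2}\leq\delta$.

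The first lemma says that on $G_j$ the factors $\kappa_k$ reproduce the Gaussian likelihood ratio.

\begin{lemma}\label{lem:lik}
Assume $G_j$, and let $J$ be a union of at most $\lambda^2$ components of $\Lambda$ in $H_j$. Let $\mathcal K_k$ be the set of components of $J$ in $H_{k-1}$. Then
\[
\Big|\sum_{k=1}^j\Big(\sum_{C\in\mathcal K_k}\log\kappa_k(C)-\ip{v_J}{\xi_k}_k-\tfrac12\|v_J\|_k^2\Big)\Big|\leq|J| .
\]
\end{lemma}

\begin{proof}
Fix $k$ and drop it from the notation. Each $C\in\mathcal K$ is a component of $\Lambda$ in $H_{k-1}$, hence a piece. The argument of $\psi$ in $\kappa(C)$ equals
\[
\ip{v_C}\xi-\tfrac12\|v_C\|^2+\sum_{C'}\Big(\ip{v_C}{v_{C'}}-\big[\ip{v_C}{v_{C'}}\big]_\gamma\Big)+h_C(\Lambda)-\hat h_C,
\]
where $C'$ runs through the components of $\Lambda$ in $H_{k-1}$. A term of the sum vanishes unless $C'=C$ or $C'$ collides with $C$. By (b) there are at most $t$ such $C'$, and all of them lie in $J$. So the argument is at most $\frac12+2t\rho^2+\delta\leq1$, and it equals $\log\kappa(C)$. It also differs from $\ip{v_C}\xi-\frac12\|v_C\|^2+\ip{v_C}{v_J}$ by at most $|J|\gamma+\delta$. Summing over $C$ gives
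\[
\Big|\sum_{C\in\mathcal K}\log\kappa(C)-\ip{v_J}\xi-\tfrac12\|v_J\|^2\Big|
\leq|J|(|J|\gamma+\delta)+\frac12\sum_{C\neq C'\in\mathcal K}|\ip{v_C}{v_{C'}}| .
\]
A term of the last sum is at most $\gamma$, unless $C$ and $C'$ collide, in which case it is at most $2\rho^2$. Colliding components are merged, so by (b) there are at most $t|J|$ colliding pairs in all rounds together. As $|J|\leq t\lambda^2$, the total error is at most $|J|\big(T(2|J|\gamma+\delta)+2t\rho^2\big)\leq|J|$.
\end{proof}

The next lemma is the centre of the argument. Although the geometry depends on the data, the components of $\Lambda$ are no more concentrated than independent draws from the weights.

\begin{lemma}\label{lem:dom}
Let $\TT$ be the transcript of the first $j$ rounds.
\begin{itemize}
\item[(i)] Let $B_1,\dots,B_m\in\CC_j$ be disjoint, with $m\leq\lambda^2$ and union $J$. For every $\Lambda'\subset\Omega\setminus J$,
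\begin{multline*}
\P\big(G_j,\ \Lambda=\Lambda'\cup J,\ \text{each $B_i$ is a component of $\Lambda$ in $H_j$}\ \big|\ \TT\big)\\
\leq\P(\Lambda=\Lambda'\mid\TT)\prod_{i=1}^m\theta^{|B_i|}u_j(B_i).
\end{multline*}
\item[(ii)] Let $\TT_\tau$ be the transcript up to time $\tau$ of the survey of round $j+1$. For every $E\in\CC_j$,
\[
\P(G_j,\ E\subset R_{j+1}\mid\TT_\tau)\leq\theta\, r_\tau(E).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix a transcript for which $\Lambda=\Lambda'\cup J$ lies in the event in (i). We compare the joint density of $(\Lambda,(R_k)_{k\leq j},\TT)$ with that of $(\Lambda',(R_k\setminus J)_{k\leq j},\TT)$. The transcript is the same, so all functions of it agree. The ratio of the densities is a product of three kinds of factors.

The law of $\Lambda$ contributes $(p/(1-p))^{|J|}$.

The observations contribute
\[
\prod_{k=1}^j\exp\Big(\tfrac12\|\xi_k+v_J\|_k^2-\tfrac12\|\xi_k\|_k^2\Big)\leq e^{|J|}\prod_{k=1}^j\prod_{C\in\mathcal K_k}\kappa_k(C),
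\]
by Lemma~\ref{lem:lik}.

It remains to consider the samples and surveys. The density of a record of announcements is the product of the rates of the announced sets, times $\exp(-\int\text{total rate})$. Removing $J$ can only lower the rates, so the ratio of the exponentials is at most one. The rate of $E$ in round $k$ changes only if $E\subset R_k$ and $E$ meets $J$. Since $E$ is connected, this means that $E\subset R_k\cap C$ for exactly one $C\in\mathcal K_k$. The ratio of the two rates is then $1+1/r_{\tau-}(E)$. Together with the probability of $R_k\cap J$, round $k$ therefore contributes at most
\[
\prod_{C\in\mathcal K_k}\frac{w_1(C,R_k\cap C)}{u_{k-1}(C)} .
\]
Summing over the possible sets $R_k\cap J$ turns this into $\prod_{C\in\mathcal K_k}u_k'(C)/u_{k-1}(C)$.

By Step 4, the product over $k$ telescopes:
\begin{equation}\label{telescope}
\prod_{k=1}^j\prod_{C\in\mathcal K_k}\frac{u_k'(C)\kappa_k(C)}{u_{k-1}(C)}=\Big(\frac{|\Omega|}Z\Big)^{|J|}\prod_{i=1}^mu_j(B_i).
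\end{equation}
Moreover $ep/(1-p)\leq6p=\theta Z/|\Omega|$. Summing over the sets $R_k\setminus J$ and dividing by the density of $\TT$ proves (i).

For (ii), apply the same comparison with $m=1$ to the longer transcript, without summing over $R_{j+1}\cap B$. After summation over $\Lambda'$ it gives
\[
\P\big(G_j,\ B\text{ is a component of $\Lambda$ in $H_j$},\ R_{j+1}\cap B=R\ \big|\ \TT_\tau\big)\leq\theta\, w_\tau(B,R).
\]
On $G_j$, a connected set $E\subset R_{j+1}$ lies in a component $B\in\CC_j$. So it suffices to sum over all $(B,R)$ with $E\subset R$.
\end{proof}

Part (ii) shows that, seen from the transcript, the announcements caused by the sample are hidden among those made at rate $r_\tau$. This is what keeps the survey under control. The following lemma is proved in Appendix~\ref{app:survey}, using only Lemma~\ref{lem:dom} and \eqref{def:q}.

\begin{lemma}\label{lem:survey}
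On $G_{j-1}$, apart from an event of probability $O(\delta)$, the survey of round $j$ satisfies
\begin{equation}\label{survey}
\sum_B\big(u_j'(B)-u_{j-1}(B)\big)=O(\delta Z),\qquad \sum_Bu_j'(B)q_P(B)=O(\lambda^2),\qquad|\hat h_P-h_P(\Lambda)|\leq\delta
\end{equation}
for all $P\in\PP_j$.
\end{lemma}

We can now show that the good events persist.

\begin{lemma}\label{lem:step}
For $1\leq j\leq T$ we have $\P(G_{j-1}\setminus G_j)=O(\delta)$.
\end{lemma}

\begin{proof}
We work on $G_{j-1}$ and discard the event on which \eqref{survey} fails. Write $u=u_{j-1}$ and $u'=u_j'$, so that $\sum_Bu(B)\leq2Z$.

\emph{Condition (a).} The point is that a true component with large norm would have gained more weight than is available. Let $C$ be a component of $\Lambda$ in $H_{j-1}$, so $|C|\leq t$. Combine \eqref{telescope}, the inequality $u_k'\geq u_{k-1}$, Lemma~\ref{lem:lik} and (e), all for the first $j-1$ rounds. This gives
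\[
\log(2Z)\geq\log u(C)\geq-t\log|\Omega|-t-2\lambda^2+\frac14\sum_{k=1}^{j-1}\|v_C\|_k^2 .
\]
Both $\log Z$ and $\log|\Omega|$ are $O(\lambda)$, so $\sum_{k=1}^{j-1}\|v_C\|_k^2\leq9\lambda^2$. By Step 1, $\|v\|_{k-1}^2\geq(1-\alpha)\|v\|_k^2$ for all $v$. If $j-1\geq1/\alpha$, the last $1/\alpha$ terms of the sum add up to at least $\|v_C\|_{j-1}^2/(2\alpha)$. Hence $\|v_C\|_{j-1}^2\leq18\alpha\lambda^2\leq\rho^2$. If $j-1<1/\alpha$, then $\Gamma_0\succeq e^{\lambda^2}I$ gives $\|v_C\|_{j-1}^2\leq4\|v_C\|_0^2\leq4t^2e^{2\lambda-\lambda^2}\leq\rho^2$.

\emph{Condition (b).} For $C,C'\in\CC_{j-1}$ write $C\sim C'$ if some pieces $P\subset C$ and $P'\subset C'$ collide. In that case $q_P(C')=1$. By \eqref{def:q} and \eqref{survey}, for every $C$,
\begin{equation}\label{degree}
\sum_{C'\sim C}u(C')\leq2^t\gamma,\qquad\sum_{C'\sim C}u'(C')=O(\lambda^2).
\end{equation}
Call a family of $m\geq2$ disjoint sets in $\CC_{j-1}$ \emph{linked} if the graph $\sim$ on it is connected. Choose a spanning tree and sum over its vertices starting from the leaves. The first bound in \eqref{degree} gives
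\begin{equation}\label{trees}
\sum_{\text{linked},\ m\leq2t}\ \prod_{i=1}^mu(C_i)=O(\gamma Z).
\end{equation}
Suppose a set is connected in $H_j$ but not in $H_{j-1}$. Each piece inside it lies in one of its components in $H_{j-1}$, so these components form a linked family. If (b) fails, we can thus add adjacent components of $\Lambda$ in $H_{j-1}$ one at a time until we have a linked family with between $t+1$ and $2t$ elements in total. By Lemma~\ref{lem:dom}(i) and \eqref{trees}, this has probability at most $\theta^{t+1}O(\gamma Z)=O(N\theta^t)=O(\delta)$.

\emph{Conditions (c) and (e).} The first half of (c) is part of \eqref{survey}. The variable $\ip{v_P}{\xi_j}_j$ is conditionally centred Gaussian with variance at most $2\rho^2$. So the second half fails for a given $P$ with probability at most $2e^{-\lambda^4/16}$. For fixed $B$, the variable
\[
\exp\Big(-\frac12\sum_{k=1}^j\ip{v_B}{\xi_k}_k-\frac18\sum_{k=1}^j\|v_B\|_k^2\Big)
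\]
has mean one, so (e) fails for $B$ with probability at most $e^{-\lambda^2}$. Now take union bounds.

\emph{Condition (d).} First consider the sets in $\CC_j\setminus\CC_{j-1}$. We have $\kappa_j\leq e$ and
\[
\prod_iu'(C_i)\leq\prod_iu(C_i)+\sum_i\big(u'(C_i)-u(C_i)\big)\prod_{l\neq i}u'(C_l).
\]
Sum over linked families with $m\leq t$. For the first term use \eqref{trees}. For the others, root the spanning tree at $C_i$ and use \eqref{degree} and \eqref{survey}. The new sets thus have total weight $O(\lambda^{2t}\delta Z)$.

By \eqref{survey}, the sets in $\CC_{j-1}$ receive total weight at most $\sum_Bu(B)\kappa_j(B)+O(\delta Z)$. The function $\psi$ is $e$-Lipschitz, and $|a-[a]_\gamma|\leq a^2/\gamma$. So (a) and (c) give, for every piece,
\[
\kappa_j(P)\leq\psi\big(\ip{v_P}{\xi_j}_j-\tfrac12\|v_P\|_j^2\big)+e\delta+\frac e\gamma\sum_C\ip{v_P}{v_C}_j^2 ,
\]
where $C$ runs through the at most $2N$ components of $\Lambda$ in $H_{j-1}$. Multiply by $u(P)$ and sum over $P\in\PP_j$. By \eqref{frame}, the last two terms contribute $O(\delta Z+N/(\gamma L))=O(\delta Z)$.

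The first term contributes a function of $\xi_j$ whose conditional mean is at most $\sum_Pu(P)$, because $\psi(a)\leq e^a$. By the Cauchy--Schwarz inequality and \eqref{frame}, this function has Lipschitz constant at most $e\sqrt{2Z/L}$ for the norm $\|\cdot\|_j$. The Gaussian Poincar\'e inequality bounds its variance by $2e^2Z/L$. So it exceeds its mean by $\delta Z$ with probability $O(\delta)$.

Altogether the total weight grows by $O(\lambda^{2t}\delta Z)=O(\lambda^{-12}Z)$, which is at most $Z/T$.
\end{proof}

After the last round, $\Gamma_T$ differs from $TI$ essentially only in few directions. It remains to read these off.

\begin{Theorem}\label{thm:core}
For every integer $t\geq1$ there are constants $\lambda_0,c$ and a randomised algorithm with the following property. Let $(v_\omega)_{\omega\in\Omega}$ be any list in $\R^n$, let $\lambda\geq\lambda_0$ be an integer satisfying \eqref{lambda}, and put $D=S^{1+1/t}\lambda^c$. Given the list, $S$, $\sigma$, $\lambda$ and the observation \eqref{finite}, the algorithm returns in time $(|\Omega|nS\lambda)^c$ a set $F\subset\Omega$ with $|F|\leq D$. With probability at least $1-1/\lambda$,
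\[
\dist\big(f,\ \spn\{v_\omega:\omega\in F\}\big)^2\leq\sigma^2D .
\]
\end{Theorem}

\begin{proof}
We have $\P(G_0)\geq1-e^{-N/3}$, so Lemma~\ref{lem:step} gives $\P(G_T)\geq1-O(T\delta)$.

We first bound $\|v_\Lambda\|_T$. For $B\in\PP_T$ put
\[
\beta(B,\Lambda')=\frac{|\ip{v_B}{v_{\Lambda'}}_T|}{1+\|v_{\Lambda'}\|_T},
\]
and put $\beta=0$ for other $B$. This function is determined by the first $T-1$ rounds. If (d) holds after these rounds, then \eqref{frame} gives $\sum_Bu_{T-1}(B)\beta(B,\Lambda')\leq\sqrt{2Z/L}\leq\sqrt Z$ for every $\Lambda'$. Lemma~\ref{lem:dom}(i) with $m=1$ therefore yields
\[
\E\Big[\one_{G_{T-1}}\sum_C\beta(C,\Lambda\setminus C)\Big]\leq\theta\sqrt Z ,
\]
where $C$ runs through the components of $\Lambda$ in $H_{T-1}$. By Markov's inequality, on $G_T$ and outside an event of probability $\theta$,
\[
\|v_\Lambda\|_T^2=\sum_C\|v_C\|_T^2+\sum_C\ip{v_C}{v_{\Lambda\setminus C}}_T\leq2N+\sqrt Z\,(2+\|v_\Lambda\|_T).
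\]
This implies $\|v_\Lambda\|_T\leq3\sqrt Z$.

Next we sparsify $\Gamma_T$ by ridge leverage sampling, cf.~\cite{alaoui}. Write
\[
\Gamma_T=TI+\sum_{j=1}^T(1-\alpha)^{T-j}M_j=TI+\sum_{|P|\leq t}c_Pv_Pv_P^\top,\qquad c_P\geq0 .
\]
Since $\Gamma_T\succeq(1-\alpha)^{T-j}\Gamma_j$, on $G_T$ we have
\[
d_*:=\sum_Pc_P\|v_P\|_T^2\leq\sum_{j=1}^T\tr(\Gamma_j^{-1}M_j)\leq T\cdot L\cdot2Z\cdot2^t\cdot2\rho^2\leq TLZ .
\]
Draw $m=\lceil32\lambda TLZ\rceil$ sets $P_1,\dots,P_m$ independently, with probabilities $c_P\|v_P\|_T^2/d_*$. (If $d_*=0$, then $\Gamma_T=TI$ and none are needed.) The matrices
\[
\frac1m\,\Gamma_T^{-1/2}\Big(TI+d_*\frac{v_{P_i}v_{P_i}^\top}{\|v_{P_i}\|_T^2}\Big)\Gamma_T^{-1/2},\qquad i=1,\dots,m,
\]
are independent and positive semidefinite, have norm at most $(1+d_*)/m$, and their sum has mean $I$. By the matrix Chernoff inequality \cite[Theorem 1.1]{tropp12}, the sum is $\succeq I/2$ except with probability $n\exp(-m/(8+8d_*))\leq e^{-\lambda}$.

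Output $F=\Lambda_0\cup P_1\cup\dots\cup P_m$. Every unit vector $z$ orthogonal to all $v_\omega$, $\omega\in F$, then satisfies $z^\top\Gamma_Tz\leq2T$. Hence, by Lemma~\ref{lem:decoy},
\[
(z^\top f)^2=(z^\top v_\Lambda)^2\leq z^\top\Gamma_Tz\cdot\|v_\Lambda\|_T^2\leq18TZ .
\]
Since $Z=6N^{1+1/t}/\delta$, both $18TZ$ and $|F|\leq2N+tm$ are at most $D$ for a suitable $c$. All failure probabilities add up to less than $1/\lambda$.

Finally, we stop and return $F=\emptyset$ if the decoys cannot be formed, if $|\Lambda_0|>2N$, or if a survey makes more than $Z$ announcements. By \eqref{survey}, this happens only on events already discarded. Each step enumerates sets of size at most $t$, or pairs of them, and the rates are constant between announcements. This gives the bound on the running time.
\end{proof}

\section{Recovery from Random Measurements}\label{sec:cs}

We return to the model \eqref{model}. Quantising the coefficients turns Theorem~\ref{thm:core} into a statement on regression. The normalisation of $\sensing$ and $\sigma$ below can always be reached by dividing both by a common factor.

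\begin{corollary}\label{cor:regression}
For every $\eps>0$ there are a constant $c$ and a randomised algorithm with the following property. Let $\sensing\in\R^{n\times K}$ be any matrix with columns of norm at most $2$, and let $x$ be as in \eqref{model}. Let $\sigma\in(0,1]$, $\eta\in(0,\frac12]$ and $\ell=\eta^{-1}\log(4nKS/\sigma)$. Suppose that
\[
s=\sensing x+\sigma g+\zeta,\qquad\|\zeta\|_2\leq\eta\sigma/5,
\]
where $g$ is standard Gaussian and independent of $(x,\zeta)$. Given $s,\sensing,\nu,S,\sigma,\eta$, the algorithm returns in time $(nKS/(\sigma\eta))^c$ a vector $\hat x$ with at most $S^{1+\eps}\ell^c$ non-zero entries. With probability at least $1-\eta$,
\[
\|\sensing(\hat x-x)\|_2^2\leq\sigma^2S^{1+\eps}\ell^c .
\]
\end{corollary}

\begin{proof}
Put $\eta'=\eta/5$ and $t=\lceil1/\eps\rceil$. With probability at least $1-\eta'$, all $|x_a|$ are at most $S/\eta'$. Truncate the coefficients at this level and round them to multiples of $\eta'\sigma/(2S)$. The resulting law of $(i_a,x_a)$ lives on $Q=O(KS^2/(\eta^2\sigma))$ points. It is within total variation distance $\eta'/S$ of the uniform law on a list $\Omega$ of $\lceil QS/\eta'\rceil$ such points, repetitions being allowed. To each entry of the list attach the corresponding multiple of a column of $\sensing$.

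We obtain a coupling with a sum $f$ as in \eqref{finite}, independent of $g$, such that $\|\sensing x-f\|_2\leq\eta'\sigma$ with probability at least $1-2\eta'$. On this event $s$ differs from $f+\sigma g$ by a shift of norm at most $2\eta'\sigma$. Such a shift changes the law of $\sigma g$ by at most $\eta'$ in total variation.

Apply Theorem~\ref{thm:core} to $s$ with $\lambda=\lceil C\ell\rceil$, where $C=C(t)$ is so large that \eqref{lambda} holds and $\lambda\geq\max\{\lambda_0,1/\eta'\}$. We get at most $D$ columns of $\sensing$. With probability at least $1-4\eta'$, their span $V$ satisfies $\dist(\sensing x,V)\leq\sigma(\sqrt D+1)$.

Let $\hat x$ be a least squares fit to $s$ on these columns, and let $\Pi_V$ be the orthogonal projection onto $V$. Then
\[
\|\sensing(\hat x-x)\|_2\leq\dist(\sensing x,V)+\sigma\|\Pi_Vg\|_2+\|\zeta\|_2 .
\]
There are at most $(K+1)^D$ possible spaces $V$. By Gaussian concentration and a union bound, with probability at least $1-\eta'$ all of them satisfy
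\[
\|\Pi_Vg\|_2\leq\sqrt D+\sqrt{2D\log(K+1)+2\log(1/\eta')} .
\]
Enlarging $c$ gives the claim.
\end{proof}

For compressed sensing we use the same class of matrices as \cite{rsv}. We assume that, for some $c_0>0$, all $v\in\R^d\setminus\{0\}$ and all $a\in(0,1/3)$,
\begin{equation}\label{conc}
\P\Big(\big|\|Av\|_2^2-\|v\|_2^2\big|\geq a\|v\|_2^2\Big)\leq2e^{-c_0na^2}.
\end{equation}
This covers normalised Gaussian, Bernoulli and isotropic subgaussian matrices.

\begin{Theorem}\label{thm:cs}
For every $\eps>0$ there are a constant $c=c(\eps,c_0)$ and a randomised decoder with the following property. Let $\dico\in\R^{d\times K}$ be any dictionary and let $y$ be as in \eqref{model}. Let $\sigma\in(0,1]$, $\eta\in(0,\frac12]$ and $\ell=\eta^{-1}\log(4KS/\sigma)$. Let $A\in\R^{n\times d}$, with $n\leq d\leq K$, be independent of the signal and satisfy \eqref{conc}. Assume that
\[
n\geq S^{1+\eps}\ell^c .
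\]
Let $s=Ay+\zeta$, where the noise is known to be of one of the following two types:
\begin{itemize}
\item[(i)] $\zeta$ is arbitrary with $\|\zeta\|_2\leq\eta\sigma/5$, for instance $\zeta=0$;
\item[(ii)] $\zeta$ has law $\mathcal N(0,\sigma^2I)$ and is independent of $A$ and the signal.
\end{itemize}
Then the decoder returns in time $(KS/(\sigma\eta))^c$ a combination $\hat y$ of at most $S^{1+\eps}\ell^c$ atoms such that, with probability at least $1-2\eta$,
\[
\|\hat y-y\|_2^2\leq\sigma^2S^{1+\eps}\ell^c\leq n\sigma^2 .
\]
\end{Theorem}

\begin{proof}
Let $D$ be the sparsity bound of Corollary~\ref{cor:regression}. Apply \cite[Lemma 2.1]{rsv} to an orthonormal basis of a fixed subspace of dimension at most $D+S$. It shows that $A$ preserves squared norms on this subspace up to factors $\frac12$ and $\frac32$, except with probability $2\cdot25^{D+S}e^{-c_1n}$, where $c_1>0$ depends only on $c_0$. We take a union bound over the spans of at most $D+S$ atoms. If $c$ is large enough, then with probability at least $1-\eta$,
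\begin{equation}\label{drip}
\tfrac12\|\dico z\|_2^2\leq\|A\dico z\|_2^2\leq\tfrac32\|\dico z\|_2^2\qquad\text{for all $z$ with at most $D+S$ non-zero entries.}
\end{equation}
Fix such an $A$. The columns of $\sensing=A\dico$ have norm at most $2$. In case (i) the decoder adds noise $\sigma g$ of its own to $s$. In both cases Corollary~\ref{cor:regression} applies, and we put $\hat y=\dico\hat x$. By \eqref{drip}, $\|\hat y-y\|_2^2\leq2\|\sensing(\hat x-x)\|_2^2$.
\end{proof}

In case (ii) the squared error is at most the expected energy of the noise. For exact measurements $\sigma$ is a free parameter, and $\sigma=\sqrt{\Delta/K}$ gives squared error at most $\Delta$. The exponent of $S$ cannot be lowered below $1$. Already for an orthonormal basis and Gaussian coefficients, of the order of $S$ measurements are needed even if the support is known.

The matrix enters only through \eqref{drip}, which is the dictionary-adapted isometry property of \cite{cenr}. So the theorem extends, with further logarithmic factors, to real subsampled Fourier or Hadamard matrices with random column signs \cite{krahmerward}.

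\begin{example}[Damped sinusoids]
Let the atoms be the normalised non-zero vectors $(e^{-ak}\cos(bk+\phi))_{k=1}^d$, with $(a,b,\phi)$ on a grid of step $d^{-10}$ in $[0,1]\times[0,\pi]^2$. Then $K=O(d^{30})$ and the coherence tends to one, so the hypotheses of \cite{rsv} fail already for $S=2$. Draw $S\leq d$ atoms uniformly, with Gaussian coefficients. By Theorem~\ref{thm:cs}, $S^{1+\eps}\,\mathrm{polylog}(d)$ Gaussian measurements suffice to reconstruct the signal in polynomial time, with error $d^{-100}$ and probability $0.99$. No separation of the frequencies is required.
\end{example}

\section{Conclusions \& Future Work}

For signals with independent terms of known law, the incoherence assumption of \cite{rsv} can be removed altogether. The price is a factor $S^\eps$ and a power of a logarithm in the number of measurements. In this model there is also no polynomial gap between efficient and minimax prediction in sparse regression, for any design.

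The result has clear limits. It recovers the signal and not its coefficients, which need not be identifiable. It holds for most signals and not uniformly, and the failure probability enters polynomially. The accuracy appears under the logarithm, so we do not obtain exact recovery from a fixed number of measurements. The exponent $c$ is large, and we do not claim that the decoder is practical.

Two questions seem most pressing. The first is whether the law of the coefficients must be known. We need it to produce decoys that are exchangeable with the true terms. The second is whether $S\,\mathrm{polylog}(K)$, or even $CS\log K$, measurements suffice in polynomial time. The factor $S^{1/t}$ is what prevents clusters of more than $t$ terms, so removing it seems to require a way of handling large clusters without enumerating them.

\appendix
\section{Proof of Lemma \ref{lem:survey}}\label{app:survey}

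Condition on the transcript of the first $j-1$ rounds and write $G=G_{j-1}$. We may assume that $G$ has positive conditional probability, so that $\sum_Bu_{j-1}(B)\leq2Z$. Components refer to $H_{j-1}$, and $C$ runs through the components of $\Lambda$. On $G$ they all belong to $\CC_{j-1}$.

\medskip\noindent\emph{Growth of the weights.}
Let $\tau^*$ be the first time at which $\P(G\mid\TT_\tau)<\theta$. By optional stopping, $\P(G,\ \tau^*\leq1)\leq\theta$.

The event $G$ is decided before the survey starts, so conditioning on it does not change the rates given $R_j$. The rate of a counting process in a smaller filtration is the conditional expectation of its rate in the larger one, see \cite[Chapter II]{bremaud}. Thus, under $\P(\cdot\mid G)$ and in the filtration $(\TT_\tau)$, the set $E$ is announced at rate
\[
r_\tau(E)+\P(E\subset R_j\mid\TT_\tau,G).
\]
By Lemma~\ref{lem:dom}(ii), this is at most $2r_\tau(E)$ for $\tau<\tau^*$.

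For a function $q:\CC_{j-1}\to[0,1]$ put
\[
W_\tau(q)=\sum_{(B,R):\,R\neq\emptyset}w_\tau(B,R)\,q(B).
\]
An announcement of $E$ raises $W_\tau(q)$ by
\[
\Delta_\tau(E)=\frac1{r_\tau(E)}\sum_{(B,R):\,E\subset R}w_\tau(B,R)q(B)\in[0,1],
\]
evaluated just before the jump. Moreover $\sum_Er_\tau(E)\Delta_\tau(E)\leq2^tW_\tau(q)$. Let $a(\tau)=\exp(-2^{t+2}\tau)$. Since $e^z-1\leq2z$ on $[0,1]$, the drift of $\exp(a(\tau)W_\tau)$ before $\tau^*$ is at most
\[
e^{aW_\tau}\Big(a'W_\tau+\sum_E2r_\tau(E)\cdot2a\Delta_\tau(E)\Big)\leq0 .
\]
So the stopped process is a supermartingale, and
\[
\P\big(G,\ \tau^*>1,\ a(1)W_1(q)\geq W_0(q)+\lambda^2\big)\leq e^{-\lambda^2}.
\]
For $q=1$ we have $W_0\leq2t\delta Z$, and $\lambda^2\leq\delta Z$. For $q=q_P$ we have $W_0\leq\gamma$ by \eqref{def:q}. Hence on $G$, outside an event of probability $O(\delta)$,
\begin{equation}\label{W}
W_1(1)=O(\delta Z)\qquad\text{and}\qquad W_1(q_P)=O(\lambda^2)\quad\text{for all }P\in\PP_j .
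\end{equation}
Since $\sum_B(u_j'(B)-u_{j-1}(B))q(B)=W_1(q)-W_0(q)$, the first two claims in \eqref{survey} follow.

\medskip\noindent\emph{Correlations with the true components.}
Fix $P\in\PP_j$ and let $m=\lambda^2$. Consider the sum of $\prod_{i=1}^mq_P(C_i)$ over all ordered $m$-tuples of distinct components of $\Lambda$. By Lemma~\ref{lem:dom}(i) and \eqref{def:q}, its expectation on $G$ is at most $1$. If $\sum_Cq_P(C)>2m$, the sum is at least $m^m$, because $q_P\leq1$. Therefore, on $G$ and outside an event of probability $e^{-\lambda^2}$,
\begin{equation}\label{qsum}
\sum_Cq_P(C)\leq2\lambda^2 .
\end{equation}

\medskip\noindent\emph{Accuracy of the estimate.}
Suppose that $E$ is the disjoint union of non-empty sets $E_1,E_2$, and that no hyperedge inside $E$ meets both. Then $h_P(B)=h_P(B\cap E_1)+h_P(B\cap E_2)$ for all $B\subset E$, and the alternating sum in \eqref{def:h} vanishes. So $b_P$ is supported on non-empty connected sets. M\"obius inversion now gives
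\begin{equation}\label{mobius}
h_P(C)=\sum_{E\in\CC_{j-1},\,E\subset C}\delta^{|E|}b_P(E).
\end{equation}
Further, for $E\subset B\in\CC_{j-1}$,
\begin{equation}\label{bbound}
|b_P(E)|\leq t2^t\delta^{-t}\gamma\sqrt{q_P(B)}=O\big(\delta^2\sqrt{q_P(B)}\big).
\end{equation}

Put $Y=\sum_{E\in\CC_{j-1},\,E\subset R_j}b_P(E)$. Each $E$ in this sum lies in one component of $\Lambda$, so $Y=\sum_CY_C$, where $Y_C$ depends only on $R_j\cap C$. Given $\Lambda$, the $Y_C$ are independent. By \eqref{mobius} and \eqref{bbound} they have mean $h_P(C)$ and size $O(\delta^2\sqrt{q_P(C)})$. If \eqref{qsum} holds, Hoeffding's inequality gives
\[
\P\big(|Y-h_P(\Lambda)|>\delta/2\ \big|\ \Lambda\big)\leq2\exp\big(-c_2/(\delta\lambda)^2\big)\leq e^{-\lambda^2},
\]
with $c_2=c_2(t)>0$.

Finally, condition on $\Lambda$ and $R_j$. Then $\hat h_P-Y$ is the value at time $1$ of the martingale
\[
X_\tau=\sum_{E\text{ announced by time }\tau}b_P(E)-\int_0^\tau\sum_E\big(r_{\tau'}(E)+\one[E\subset R_j]\big)b_P(E)\,d\tau' .
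\]
By \eqref{bbound} its jumps are $O(\delta^2)$. Since $W_\tau$ increases with $\tau$, its predictable variation satisfies
\[
\langle X\rangle_1=O(\delta^4)\Big(W_1(q_P)+\sum_Cq_P(C)\Big).
\]
This is $O(\delta^4\lambda^2)$ when \eqref{W} and \eqref{qsum} hold. As $e^z-1-z\leq z^2$ for $|z|\leq1$, both processes $\exp(\pm\delta^{-3/2}X_\tau-\delta^{-3}\langle X\rangle_\tau)$ are supermartingales. So the probability that \eqref{W} and \eqref{qsum} hold and $|X_1|>\delta/2$ is at most
\[
2\exp\big(-\tfrac12\delta^{-1/2}+O(\delta\lambda^2)\big)\leq e^{-\lambda^2}.
\]
A union bound over $P\in\PP_j$ proves the last claim in \eqref{survey}. \qed

\end{document}
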